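\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}

\title{Tuples of bottlenecks and their application to length-space trade-offs for polynomial calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that a polynomial bound on memory can make polynomial calculus refutations exponentially longer. For every constant $c$, we construct CNFs of constant width and size $N$ that have refutations of polynomial size, although over every field each refutation keeping at most $N^c$ monomials in memory has length $2^{\Omega(N/\log^3 N)}$. This is optimal up to the polylogarithmic factor in the exponent. The best previous lower bound for polynomial calculus in this regime, due to Beck, Nordstr\"om and Tang, was $N^{\Omega(\log\log N/\log\log\log N)}$.

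We also determine the cost of saving memory on CNFs of bounded treewidth. For each sufficiently large $k$, we give $n$-variable CNFs of treewidth at most $k$ that have refutations of size $2^{O(k)}n$ but need length $n^{\Omega(k)}$ in space $2^{\varepsilon k}$, where $\varepsilon>0$ is a universal constant. This matches the divide-and-conquer upper bound. Both results follow from one theorem, which converts the decision tree depth of an arbitrary unsatisfiable $3$-CNF into a tight bound on length in bounded space.

The obstacle is that a random restriction cannot simplify all the memory configurations of a long refutation. Much as in Razgon's method for read-once branching programs, we treat configurations as bottlenecks and count tuples drawn from many of them at once. This shows that all the configurations met by a binary search become simple outside one small set of variables.
\end{abstract}

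\section{Introduction}
In this paper we study the relation between time and memory in \emph{polynomial calculus}, the proof system that models Gr\"obner basis computations \cite{CEI}. We work with its stronger version PCR, whose space is the number of monomials held in memory \cite{ABRW}. Every unsatisfiable CNF of constant width and size $N$ has a refutation of space $O(N)$ and length $2^{O(N)}$. Suppose that the CNF also has a refutation of polynomial size. How long must a refutation be if it may use space $N$, or $N^{100}$?

For space well below $N$, exponential trade-offs are known for resolution \cite{BN} and for PCR \cite{HN,BNT}. These arguments say nothing once the whole formula fits in memory; see the survey \cite{Nor}. Beame, Beck and Impagliazzo \cite{BBI} obtained the first trade-off for superlinear space, and Beck, Nordstr\"om and Tang \cite{BNT} extended it from resolution to PCR. For Tseitin formulas of size $N$ and treewidth $O(k)$, they proved that a refutation of space $S$ over a field of odd characteristic has size
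\begin{equation}\label{old}
\left(2^{\Omega(k)}/S\right)^{\Omega(\log\log N/\log\log\log N)}.
\end{equation}
To our knowledge this has remained the best bound for PCR. The more recent supercritical trade-offs of \cite{RFJNP,GMRS} concern depth and width rather than space.

The bound \eqref{old} leaves two questions open. First, for formulas with polynomial-size refutations it is barely superpolynomial, so it is consistent with every such formula having a quasipolynomial PCR refutation in linear space. We show that the loss can be exponential. For every $c$, there are CNFs with refutations of size $N^{O(c)}$ that require length $2^{\Omega(N/\log^3N)}$ in space $N^c$, over every field (Theorem \ref{exptrade}).

The second question goes back to Alekhnovich and Razborov \cite{AR}. A CNF with $n$ variables and treewidth $k$ can be refuted by dynamic programming in length $2^{O(k)}n$, or by divide and conquer in length $n^{O(k)}$ and space $O(k\log n)$. They asked whether an algorithm can be as fast as the former while using polynomial space. For PCR, \eqref{old} rules this out, but it leaves a wide gap below $n^{O(k)}$. We close the gap: in space $2^{\varepsilon k}$, length $n^{\Omega(k)}$ is necessary (Theorem \ref{twtrade}).

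Both results are instances of Theorem \ref{main}. From an unsatisfiable $3$-CNF $F$ and an integer $w$ we build a CNF $\Phi(F,w)$ of constant width and size $O(|F|w^3)$. A narrow refutation of $F$ gives a refutation of $\Phi(F,w)$ that is larger by a factor $2^{O(w)}$. In space $2^{w/700}$, however, the length must be $2^{\Omega(wD(F))}$, where $D(F)$ is the depth of the best decision tree that finds a falsified clause of $F$.

Our approach resembles a lower bound of Razgon \cite{Razgon} for read-once branching programs, whose language of multiple bottlenecks we adopt. In his setting no single cut of the program can be shown to be large. He therefore assigns to each path a tuple of vertices, one from each of many cuts, or \emph{bottlenecks}. A tuple fixes the values of a large set of variables, so it accounts for an exponentially small fraction of the assignments. This fraction is then compared with the number of tuples.

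Our bottlenecks are the memory configurations visited by a binary search through the refutation, and our tuples consist of monomials from these configurations. The probability that a tuple survives a random restriction is exponentially small in the number of variables it covers. The same comparison shows that, in a refutation of length $T$, an entire search can be served by one set of $O(\log T)$ exceptional variables. A union bound over tuples also occurs in \cite{BBI,BNT}. There it is applied anew at each level of a recursion, to a fixed progress measure with logarithmically many values, and this is what limits the exponent in \eqref{old}. We pay once for the whole search, and we use the exceptional variables to choose the queries of a decision tree for $F$.

The remaining difficulty is algebraic. A narrow clause can be falsified by fixing a few variables, whereas a polynomial of low degree may involve all of them. The search therefore needs a test for whether a polynomial represents progress, and the outcome of the test must not change when the decision tree makes further queries. We design $\Phi(F,w)$ so that such a test exists.

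Several ingredients are borrowed. Binary search over configurations was used by Huynh and Nordstr\"om \cite{HN}, and extracting a decision tree follows the pattern of Raz and McKenzie \cite{RM}. Splitting values into additive shares and multiplying them share by share comes from private circuits \cite{ISW}. Our test builds on the character method for Tseitin formulas \cite{BGIP,Gri}. The random restriction is the usual one for XOR substitution \cite{Ben}, and the greedy choice of a tuple is similar to that in the multi-switching lemma \cite{Has}.

Section \ref{sec:prelim} defines the proof system and the formulas. Section \ref{sec:trivial} develops the test. Section \ref{sec:lower} proves the lower bound and derives the two trade-offs. The appendices contain the upper bounds and a known fact about pebbling.

\section{Preliminaries}\label{sec:prelim}

{\bf CNFs and decision trees.}
Logarithms are to base $2$, and $[w]=\{1,\dots,w\}$. The \emph{size} $|F|$ of a CNF $F$ is its number of clauses, and its \emph{width} is the largest number of literals in a clause. Its treewidth is that of its primal graph. We identify \emph{true} with $1$. A partial assignment is \emph{safe} if it falsifies no clause of $F$. For unsatisfiable $F$, let $D(F)$ be the least depth of a decision tree in which the answers along each root-leaf path falsify a clause of $F$.

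\begin{definition}[{\bf PCR refutations}]
Fix a field $\mathbb F$. With each Boolean variable $z$ we associate two formal variables, $z$ and $\bar z$. A clause is represented by the monomial that has a factor $\bar z$ for each positive literal $z$ and a factor $z$ for each negative literal $\neg z$. The \emph{axioms} of a CNF are the monomials of its clauses and the polynomials $z^2-z$ and $z+\bar z-1$.

A \emph{refutation} is a sequence $M_0,\dots,M_T$ of finite sets of polynomials, called \emph{configurations}, with $M_0=\emptyset$ and $1\in M_T$. Each member of $M_{t+1}$ must be a linear combination of axioms, members of $M_t$, and products of a member of $M_t$ with one formal variable. The \emph{length} of the refutation is $T$. Its \emph{space} is the largest number of distinct monomials occurring in one configuration.
\end{definition}

The usual definition allows only one new polynomial per step and counts monomials with repetitions. Ours is more permissive, which strengthens the lower bounds. All our upper bounds hold under the usual definition, where the \emph{size} of a refutation is the total number of monomials in the polynomials it derives.

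{\bf Shares.}
Let $F$ be an unsatisfiable $3$-CNF without an empty clause. We write each clause as an ordered triple of literals, repeating a literal if necessary. Let $q\in\{2,3\}$ and $w\geq2$. For each variable $v$ of $F$, introduce variables $x_{v,1},\dots,x_{v,w}$ over $\mathbb Z_q$, the \emph{shares} of $v$. Put $X_v=\sum_i x_{v,i}$.

For a literal $\ell$ we define $\ell^{(1)},\dots,\ell^{(w)}$ as follows. If $\ell=\neg v$, then $\ell^{(i)}=x_{v,i}$. If $\ell=v$, then $\ell^{(1)}=1-x_{v,1}$ and $\ell^{(i)}=-x_{v,i}$ for $i>1$. Thus $\sum_i\ell^{(i)}$ equals $X_v$ in the first case and $1-X_v$ in the second.

{\bf Grids and constraints.}
For each clause $C=(\ell_1,\ell_2,\ell_3)$, take a separate grid graph $H_C$ with $w$ rows and $w^2$ columns, and orient its edges arbitrarily. Index the rows by $[w]$ and the columns by $[w]^2$, in any order. The vertex $u$ in row $i_1$ and column $(i_2,i_3)$ has \emph{charge}
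\[
\gamma_u(x)=\ell_1^{(i_1)}\ell_2^{(i_2)}\ell_3^{(i_3)}.
\]
Each edge $e$ has a variable $y_e$ over $\mathbb Z_q$. The \emph{constraint} of $u$ is
\[
\sum_{e\text{ leaving }u}y_e-\sum_{e\text{ entering }u}y_e=\gamma_u(x).
\]
It involves at most $7$ variables. The left-hand sides sum to zero over $H_C$, while the total charge is
\begin{equation}\label{total}
\sum_{u\in V(H_C)}\gamma_u(x)=\prod_{j=1}^3\Big(\sum_{i=1}^w\ell_j^{(i)}\Big).
\end{equation}
If $C$ is falsified by the assignment that makes $v$ true exactly when $X_v\neq0$, then \eqref{total} is nonzero. Hence the constraints have no common solution.

Let $Y$ be the set of all shares and edge variables. For a variable $v$ of $F$, let $Y_v$ consist of the shares of $v$ and the edge variables of all grids $H_C$ such that $v$ occurs in $C$. Each element of $Y$ lies in at most three sets $Y_v$.

{\bf The CNFs $\Phi_q(F,w)$ and $\Phi(F,w)$.}
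Replace each $\xi\in Y$ by the sum modulo $q$ of $2(q-1)$ new Boolean variables, the \emph{bits} of $\xi$. Write each constraint as a CNF with one clause for each violating assignment to the bits of its variables. The conjunction of these CNFs is $\Phi_q(F,w)$.

To handle all fields at once, take $\Phi_2(F,w)$ and $\Phi_3(F,w)$ on disjoint variables, and let $s$ be a new variable. Add $s$ to every clause of the former and $\neg s$ to every clause of the latter. All these clauses together form $\Phi(F,w)$. This CNF has width at most $29$, and it has $\Theta(|F|w^3)$ clauses and variables.

\section{Light functions and triviality}\label{sec:trivial}
Throughout this section we fix $F$, $q$ and $w\geq600$, and put $a=\lfloor w/60\rfloor\geq10$. We also fix a field of characteristic other than $q$ that contains a primitive $q$-th root of unity $\omega$. A \emph{function} is a map from $\mathbb Z_q^Y$ to this field. We write its argument as $(x,y)$, where $x$ lists the shares and $y$ the edge variables.

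Our goal is Theorem \ref{structure}. It divides functions of low degree into trivial and nontrivial ones, in a way that respects inferences and is unaffected by assigning more variables of $F$.

\begin{definition}[{\bf Light sets and functions}]
Let $\beta$ be a partial assignment to the variables of $F$. A set $U\subseteq Y$ is \emph{$(\beta,j)$-light} if $|U\cap Y_v|\leq2aj$ for every $v$ not assigned by $\beta$. For $j=1$ we say \emph{$\beta$-light}. A function is \emph{$\beta$-light} if it is a sum of functions each of which depends only on a $\beta$-light set of variables.
\end{definition}

A $\beta$-light function remains light when $\beta$ is extended. We say that $x$ \emph{agrees with} $\beta$ if $X_v=\beta(v)$ for all $v$ assigned by $\beta$.

{\bf Characters.}
Let $E$ be the set of edges of all the grids. For $A\in\mathbb Z_q^E$, let $\chi_A(y)=\omega^{\sum_eA_ey_e}$. Every function has a unique expansion
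\[
f(x,y)=\sum_Af_A(x)\chi_A(y).
\]
Let $Spec(f)$ be the set of $A$ for which $f_A$ is not identically zero. We call a vector $A$ $(\beta,j)$-light if the set $\{y_e\mid A_e\neq0\}$ is. If $f$ is $\beta$-light, then so is every $A\in Spec(f)$.

{\bf Gradients and potentials.}
For a map $\phi$ from the vertices of the grids to $\mathbb Z_q$, let $d\phi\in\mathbb Z_q^E$ have the value $\phi(u)-\phi(u')$ on each edge directed from $u$ to $u'$. A vector $A$ of this form is a \emph{gradient}. It determines $\phi$ up to an additive constant on each grid. We choose these constants so that, on each grid, $0$ is a most frequent value, breaking ties arbitrarily. The resulting map is the \emph{potential} $\phi_A$. Put
\[
\lambda_x(A)=
\begin{cases}
\omega^{\sum_u\phi_A(u)\gamma_u(x)}&\text{if $A$ is a gradient,}\\
0&\text{otherwise,}
\end{cases}
\qquad
\Lambda_x(f)=\sum_Af_A(x)\lambda_x(A).
\]
For a gradient $A$, the number $\lambda_x(A)$ is the value of $\chi_A$ forced by the constraints of the vertices on which $\phi_A$ is nonzero. The map $\Lambda_x$ is linear.

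\begin{definition}[{\bf Trivial functions}]
A function $f$ is \emph{$\beta$-trivial} if $\Lambda_x(f\chi_{-A})=0$ for every $x$ agreeing with $\beta$ and every $A\in Spec(f)$.
\end{definition}

\begin{lemma}\label{grid}
Let $A$ be a gradient with $r\leq w/5$ nonzero entries in $H_C$. Then $\phi_A$ is nonzero on less than a quarter of the vertices of $H_C$. Moreover, $\sum_{u\in V(H_C)}\phi_A(u)\gamma_u(x)$ depends on at most $6r$ shares.
\end{lemma}

{\bf Proof.}
Mark each row and each column of $H_C$ that contains an end of an edge $e$ with $A_e\neq0$. At most $2r$ rows and $2r$ columns are marked, so there are unmarked rows and unmarked columns. The map $\phi_A$ is constant along each of them. As every row meets every column, $\phi_A$ takes a single value on their union. Only $4r^2<w^3/4$ vertices can lie outside this union, so this value is the unique most frequent one and equals $0$.

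Thus $\phi_A(u)\neq0$ only if both the row and the column of $u$ are marked. The charges of such vertices involve one share for each marked row and two for each marked column.
$\blacksquare$

\begin{lemma}\label{mult}
Let $\beta$ be safe and let $x$ agree with $\beta$. Let $A$ and $B$ be $(\beta,3)$-light vectors, where $A$ is a gradient. Then $\lambda_x(A+B)=\lambda_x(A)\lambda_x(B)$.
\end{lemma}

{\bf Proof.}
If $B$ is not a gradient, then neither is $A+B$, and both sides vanish. Otherwise $\psi=\phi_{A+B}-\phi_A-\phi_B$ is constant on each grid. It suffices to show that $\sum_{u\in V(H_C)}\psi(u)\gamma_u(x)=0$ for each clause $C$.

Suppose that some variable $v$ of $C$ is not assigned by $\beta$. All edge variables of $H_C$ lie in $Y_v$, so each of $A$ and $B$ has at most $6a\leq w/5$ nonzero entries in $H_C$. By Lemma \ref{grid}, $\phi_A+\phi_B$ vanishes on more than half of the vertices of $H_C$. Hence the value of $\psi$ on $H_C$ is the unique most frequent value of $\phi_{A+B}$ there, which is $0$.

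Suppose instead that $\beta$ assigns all the variables of $C$. Being safe, it satisfies a literal of $C$. Since $x$ agrees with $\beta$, the corresponding factor of \eqref{total} is zero. So the total charge of $H_C$ is zero, and the sum vanishes because $\psi$ is constant on $H_C$.
$\blacksquare$

The next lemma shows that a light trivial function passes more tests than the definition demands. This is why the lightness threshold will not deteriorate from one step of the search to the next.

\begin{lemma}\label{gap}
Let $\beta$ be safe, and let $f$ be $\beta$-light and $\beta$-trivial. Then $\Lambda_x(f\chi_B)=0$ for every $x$ agreeing with $\beta$ and every $(\beta,2)$-light vector $B$.
\end{lemma}

{\bf Proof.}
We have $\Lambda_x(f\chi_B)=\sum_{A\in Spec(f)}f_A(x)\lambda_x(A+B)$. If none of the vectors $A+B$ is a gradient, this is zero. Otherwise fix $A_0\in Spec(f)$ such that $A_0+B$ is a gradient. This gradient is $(\beta,3)$-light, and $A-A_0$ is $(\beta,2)$-light for each $A\in Spec(f)$. Lemma \ref{mult} gives $\lambda_x(A+B)=\lambda_x(A_0+B)\lambda_x(A-A_0)$. Therefore
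\[
\Lambda_x(f\chi_B)=\lambda_x(A_0+B)\,\Lambda_x(f\chi_{-A_0})=0.\quad\blacksquare
\]

\begin{lemma}\label{shares}
Let $R$ be a field-valued map on $\mathbb Z_q^w$ that is a sum of maps each depending on fewer than $w/2$ coordinates. If $R$ vanishes on all vectors with a given coordinate sum, then $R$ vanishes everywhere.
\end{lemma}

{\bf Proof.}
The map $R$ is a linear combination of characters $x\mapsto\omega^{\sum_i\alpha_ix_i}$, where each $\alpha$ has fewer than $w/2$ nonzero entries. The difference of two distinct such vectors has both a zero entry and a nonzero entry, so it is not a multiple of $(1,\dots,1)$. Hence these characters remain distinct on the subgroup of vectors with coordinate sum $0$. They are therefore linearly independent on this subgroup and on each of its cosets. So all coefficients of $R$ are zero.
$\blacksquare$

\begin{theorem}\label{structure}
Let $\beta$ be safe.
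\begin{enumerate}
\item[(i)] The constant function $1$ is $\beta$-light and not $\beta$-trivial.
\item[(ii)] Let $f=\sum_ig_if_i$, where $f$ and all $g_i,f_i$ are $\beta$-light. If all $f_i$ are $\beta$-trivial, then so is $f$.
\item[(iii)] If $f$ depends only on the variables of one constraint and vanishes wherever that constraint holds, then $f$ is $\beta$-light and $\beta$-trivial.
\item[(iv)] If $f$ is $\beta$-light and $\beta'$ extends $\beta$, then $f$ is $\beta$-trivial if and only if it is $\beta'$-trivial.
\end{enumerate}
\end{theorem}

{\bf Proof.}
(i) Some $x$ agrees with $\beta$, and $\Lambda_x(1)=1$.

(ii) Let $x$ agree with $\beta$ and let $A\in Spec(f)$. Expanding each $g_i$, we get
\[
\Lambda_x(f\chi_{-A})=\sum_i\sum_{B\in Spec(g_i)}(g_i)_B(x)\,\Lambda_x(f_i\chi_{B-A}).
\]
Each $B-A$ is $(\beta,2)$-light, so every term vanishes by Lemma \ref{gap}.

(iii) Let $u$ be the vertex of the constraint. Let $A$ be the gradient of the indicator of $u$, and note that this indicator is $\phi_A$. Put $g=\chi_A-\omega^{\gamma_u(x)}$. Then $g$ vanishes exactly where the constraint holds. Hence $f=g'g$, where $g'$ equals $f/g$ wherever $g\neq0$ and equals $0$ elsewhere. The functions $f,g,g'$ depend on at most $7\leq2a$ variables, so they are $\beta$-light. For $x$ agreeing with $\beta$ and $\beta$-light $B$, Lemma \ref{mult} gives
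\[
\Lambda_x(g\chi_B)=\lambda_x(A+B)-\lambda_x(A)\lambda_x(B)=0.
\]
Thus $g$ is $\beta$-trivial, and (ii) applies.

(iv) Every $x$ agreeing with $\beta'$ agrees with $\beta$, which gives one direction. For the other, assume that $f$ is $\beta'$-trivial. Fix $A_0\in Spec(f)$ and put $R(x)=\Lambda_x(f\chi_{-A_0})$.

Write $f$ as a sum of functions $g$, each depending on a $\beta$-light set. Then $R$ is a sum of terms $g_A(x)\lambda_x(A-A_0)$, where $A\in Spec(g)$ and $A-A_0$ is a gradient. Let $v$ be a variable not assigned by $\beta$. The factor $g_A$ depends on at most $2a$ shares of $v$. Shares of $v$ occur only in the charges of grids $H_C$ such that $v$ occurs in $C$, and $A-A_0$ has at most $4a$ nonzero entries in all these grids together. By Lemma \ref{grid}, the factor $\lambda_x(A-A_0)$ depends on at most $24a$ shares of $v$. So each term depends on at most $26a<w/2$ shares of $v$.

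We know that $R$ vanishes on all $x$ agreeing with $\beta'$. Take a variable $v$ assigned by $\beta'$ but not by $\beta$. Fix all shares except those of $v$, in any way that agrees with the rest of $\beta'$. By Lemma \ref{shares}, $R$ vanishes for all values of the shares of $v$. Thus the condition on $X_v$ can be dropped. Dropping these conditions one at a time, we find that $R$ vanishes on all $x$ agreeing with $\beta$.
$\blacksquare$

\section{A polynomial calculus lower bound involving tuples of bottlenecks}\label{sec:lower}
Our main result is the following.

\begin{theorem}\label{main}
Let $F$ be an unsatisfiable $3$-CNF without an empty clause, and let $w\geq600$. Over any field, every PCR refutation of $\Phi(F,w)$ of space at most $2^{w/700}$ has length at least $2^{wD(F)/4000-1}$.
\end{theorem}

It is complemented by two upper bounds, whose proofs we defer to Appendix \ref{app:upper}.

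\begin{theorem}\label{upper}
The following hold over any field.
\begin{enumerate}
\item[(i)] If $F$ has a resolution refutation with $L$ clauses, each of width at most $3$, then $\Phi(F,w)$ has a PCR refutation of size $L\cdot2^{O(w)}$.
\item[(ii)] Let $d=w(D(F)+\log w)$. Then $\Phi(F,w)$ has a PCR refutation of length $2^{O(d)}$ and space $O(d)$.
\end{enumerate}
\end{theorem}

In particular, suppose that $D(F)\geq\log w$ and that $w$ exceeds a suitable constant multiple of $\log|F|$. Then the least length achievable in space $2^{w/700}$ is $2^{\Theta(wD(F))}$.

For the lower bound, choose $q\in\{2,3\}$ different from the characteristic of the field. Set $s$ so as to satisfy the clauses that come from the other value of $q$, and set the remaining variables of those clauses arbitrarily. This turns a refutation of $\Phi(F,w)$ into a refutation of $\Phi_q(F,w)$ without increasing its length or space. We fix such a refutation $M_0,\dots,M_T$ and denote its space by $S$. After adjoining $\omega$ to the field, we are in the setting of Section \ref{sec:trivial}.

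{\bf Restrictions.}
Divide the bits of each $\xi\in Y$ into two halves of $q-1$ bits. A \emph{restriction} $\sigma$ chooses, for each $\xi$, one of the halves and a constant in $\{0,1\}$, and gives that constant to all bits of the chosen half. The sum of the other half can take any value modulo $q$. We set that half to a fixed function of $\xi$ so that all the bits of $\xi$ sum to $\xi$. Reading $\bar z$ as $1-z$, this turns each polynomial $p$ into a function $p^\sigma$ on $\mathbb Z_q^Y$. The map $p\mapsto p^\sigma$ is linear and respects products.

The \emph{support} $Supp(m)$ of a monomial $m$ is the set of $\xi\in Y$ having a bit $z$ such that $z$ or $\bar z$ divides $m$. The function $m^\sigma$ depends only on $Supp(m)$. We say that $m$ \emph{survives} if none of its factors is made zero by the constants that $\sigma$ assigns. If $m$ does not survive, then $m^\sigma=0$. For each $\xi\in Supp(m)$, at least one of the four choices at $\xi$ prevents $m$ from surviving. Hence, for a uniformly random $\sigma$,
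\begin{equation}\label{survive}
\Pr[m_1,\dots,m_r\text{ all survive}]\leq(3/4)^{|Supp(m_1)\cup\dots\cup Supp(m_r)|}.
\end{equation}

Once $\sigma$ is fixed, we call a configuration \emph{$\beta$-light}, or \emph{$\beta$-trivial}, if $p^\sigma$ has the respective property for every member $p$.

\begin{lemma}\label{step}
Let $\beta$ be safe, and let $M_t$ and $M_{t+1}$ be $\beta$-light. If $M_t$ is $\beta$-trivial, then so is $M_{t+1}$.
\end{lemma}

{\bf Proof.}
The axioms $z^2-z$ and $z+\bar z-1$ become the zero function. The monomial of a clause becomes a function as in Theorem \ref{structure}(iii). A formal variable becomes a function of a single element of $Y$, which is $\beta$-light. So Theorem \ref{structure}(ii) applies to $p^\sigma$ for each $p\in M_{t+1}$.
$\blacksquare$

To see why tuples are needed, let us first treat each monomial separately.

\begin{proposition}\label{single}
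$TS\geq(4/3)^a$.
\end{proposition}

{\bf Proof.}
Otherwise, by \eqref{survive}, there is a restriction under which no monomial of the refutation with support of size at least $a$ survives. Then all configurations are $\emptyset$-light. By Lemma \ref{step} and induction they are all $\emptyset$-trivial, contrary to Theorem \ref{structure}(i).
$\blacksquare$

This argument cannot go beyond $2^{O(w)}$. In a longer refutation, every restriction may leave configurations that are not light. We will tolerate such configurations, and instead bound the number of variables responsible for them along a binary search.

{\bf Branches and tuples.}
Let $h=\lceil\log T\rceil$. Replacing $M_T$ by $\{1\}$ and repeating it, we may assume that the refutation is $M_0,\dots,M_{2^h}$ with $M_{2^h}=\{1\}$. A binary search starts with the interval $[0,2^h]$ and passes $h$ times to one half of the current interval. The sequence $t_1,\dots,t_h$ of midpoints it visits is a \emph{branch}. There are at most $2^h$ branches. The configurations $M_{t_1},\dots,M_{t_h}$ are the \emph{bottlenecks} of the branch.

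\begin{definition}[{\bf Expanding tuple}]
A sequence of monomials $(m_1,\dots,m_r)$, $r\geq1$, is an \emph{expanding tuple} if it satisfies two conditions.
\begin{itemize}
\item There are a branch $t_1,\dots,t_h$ and indices $j_1\leq\dots\leq j_r$ such that each $m_i$ occurs in $M_{t_{j_i}}$.
\item Each $Supp(m_i)$ has at least $a$ elements outside $\bigcup_{i'<i}Supp(m_{i'})$.
\end{itemize}
The \emph{core} of the tuple is $\bigcup_iSupp(m_i)$. The tuple \emph{survives} if all its members do.
\end{definition}

\begin{lemma}\label{tuples}
If $S\leq2^{a/10}$, then there is a restriction under which every surviving expanding tuple has a core of size at most $20h$.
\end{lemma}

{\bf Proof.}
An expanding tuple with $r$ members is specified by a branch, a nondecreasing sequence of $r$ indices, and one monomial for each index. Since $a\geq10$, the number of such tuples is at most
\[
2^h\cdot2^{h+r}\cdot S^r=4^h(2S)^r\leq4^h2^{0.2ar}.
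\]
Consider one whose core has size $\mu>20h$. We also have $\mu\geq ar$. By \eqref{survive}, the tuple survives with probability at most
\[
(3/4)^\mu<2^{-0.4\mu}\leq2^{-0.3ar}4^{-h}.
\]
So the probability that some tuple with a core of size greater than $20h$ survives is less than $\sum_{r\geq1}2^{-0.1ar}\leq1$.
$\blacksquare$

{\bf Proof of Theorem \ref{main}.}
We have $w<60(a+1)\leq66a$, so $S\leq2^{w/700}\leq2^{a/10}$. Fix a restriction $\sigma$ given by Lemma \ref{tuples}. We describe a decision tree for $F$.

The tree maintains an interval $[t^-,t^+]$, a set $Z\subseteq Y$, and the partial assignment $\beta$ formed by the answers received so far. Initially the interval is $[0,2^h]$, and $Z$ and $\beta$ are empty. While $t^+-t^->1$, the tree performs the following round with $t=(t^-+t^+)/2$, making all choices in a fixed order.
\begin{enumerate}
\item As long as $M_t$ contains a surviving monomial $m$ with $|Supp(m)\setminus Z|\geq a$, select one and add its support to $Z$.
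\item Query every unassigned variable $v$ with $|Z\cap Y_v|\geq a$, and add the answers to $\beta$. If $\beta$ now falsifies a clause of $F$, stop.
\item If $M_t$ is $\beta$-trivial, set $t^-=t$. Otherwise set $t^+=t$.
\end{enumerate}

We claim that the following invariant holds between rounds: $\beta$ is safe, both $M_{t^-}$ and $M_{t^+}$ are $\beta$-light, $M_{t^-}$ is $\beta$-trivial, and $M_{t^+}$ is not. At the start this follows from $M_0=\emptyset$ and Theorem \ref{structure}(i).

Consider a round in which the tree does not stop. Step 2 extends $\beta$ to a safe assignment. The configurations at the two ends remain light, and by Theorem \ref{structure}(iv) the first remains trivial and the second nontrivial. Now let $m$ be a surviving monomial of $M_t$, and let $v$ be unassigned after step 2. Then
\[
|Supp(m)\cap Y_v|\leq|Supp(m)\setminus Z|+|Z\cap Y_v|<2a.
\]
Hence $M_t$ is $\beta$-light, and step 3 preserves the invariant.

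If the tree completed all $h$ rounds, the invariant would hold with $t^+=t^-+1$, contradicting Lemma \ref{step}. So, whatever the answers, the tree stops at a falsified clause.

It remains to count the queries along one path of the tree. Let $Z$ denote the final value of the set. The midpoints visited form an initial part of a branch. Therefore the monomials selected in step 1, over all rounds together, form a surviving expanding tuple with core $Z$. By the choice of $\sigma$, we have $|Z|\leq20h$. Each queried variable $v$ satisfies $|Z\cap Y_v|\geq a$, and $\sum_v|Z\cap Y_v|\leq3|Z|$. So there are at most $60h/a$ queries.

We conclude that $D(F)\leq60h/a$, and hence $h\geq aD(F)/60\geq wD(F)/4000$. The theorem follows since $T\geq2^{h-1}$.
$\blacksquare$

To obtain the two trade-offs, we choose $F$ in two ways. The first choice uses a known property of pebbling formulas \cite{PTC,BIW}, which we derive in Appendix \ref{app:peb} in the form needed here.

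\begin{proposition}\label{peb}
For every sufficiently large $n$, there is a $3$-CNF $P_n$ with $n+1$ clauses such that $D(P_n)=\Omega(n/\log n)$ and $P_n$ has a resolution refutation with $O(n)$ clauses of width at most $3$.
\end{proposition}

\begin{theorem}\label{exptrade}
For every constant $c\geq1$, there is an infinite class of CNFs of width at most $29$ such that the following hold over every field, for each member of size $N$.
\begin{enumerate}
\item[(i)] There is a PCR refutation of size $N^{O(c)}$.
\item[(ii)] Every PCR refutation of space at most $N^c$ has length $2^{\Omega(N/\log^3N)}$, where the hidden constant depends only on $c$.
\end{enumerate}
\end{theorem}

{\bf Proof.}
Take $\Phi(P_n,w)$ with $w=\lceil1400c\log n\rceil$ and $n$ sufficiently large. Then $N=\Theta(nw^3)$, so $n\leq N\leq n^2$. Theorem \ref{upper}(i) gives a refutation of size $n2^{O(w)}=N^{O(c)}$. Since $N^c\leq n^{2c}\leq2^{w/700}$, Theorem \ref{main} applies to refutations of space $N^c$. It gives length $2^{\Omega(wn/\log n)}$, and $wn/\log n\geq n=\Omega(N/\log^3N)$.
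$\blacksquare$

With $w=\lceil\log^2n\rceil$, the same calculation gives a single class that is hard for all polynomial space bounds. Its members have refutations of size $N^{O(\log N)}$ but require length $2^{\Omega(N/\log^5N)}$ in space $N^{\varepsilon\log N}$, for a universal constant $\varepsilon>0$.

\begin{theorem}\label{twtrade}
For every sufficiently large $k$, there is an infinite class of CNFs of width at most $29$ and treewidth at most $k$ such that the following hold over every field, for each member with $n$ variables.
\begin{enumerate}
\item[(i)] There is a PCR refutation of size $2^{O(k)}n$.
\item[(ii)] There is a PCR refutation of length $n^{O(k)}$ and space $O(k\log n)$.
\item[(iii)] Every PCR refutation of space at most $2^{k/10^4}$ has length $n^{\Omega(k)}$.
\end{enumerate}
The class has a member with $n=\Theta(Lk^3)$ for each integer $L\geq k^3$. All hidden constants are universal.
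\end{theorem}

{\bf Proof.}
Let $w=\lfloor k/13\rfloor$ and take $\Phi(F_L,w)$, where
\[
F_L=(v_1)\wedge(\neg v_1\vee v_2)\wedge\dots\wedge(\neg v_{L-1}\vee v_L)\wedge(\neg v_L).
\]
Then $n=\Theta(Lk^3)$, so $\log L=\Theta(\log n)$. Each of the $L+1$ clauses of $F_L$ is the only falsified clause under some assignment. Hence a decision tree needs $L+1$ leaves, and $D(F_L)\geq\log L$. Binary search gives $D(F_L)=O(\log L)$. Deriving $v_1,v_2,\dots,v_L$ in turn refutes $F_L$ with $O(L)$ clauses of width at most $2$. As $w/700\geq k/10^4$ for large $k$, statements (i)--(iii) follow from Theorems \ref{main} and \ref{upper}.

To bound the treewidth, fix $q$. List the grids in the order of the clauses, and the vertices of each grid column by column. For each vertex $u$ of a grid $H_C$, form a bag containing $s$ and the bits of the following variables: the shares of the at most two variables of $C$, the variables of the edges at $u$, and the variables of the at most $w+1$ edges joining a vertex before $u$ to a vertex after $u$. The clauses encoding the constraint of $u$ lie within this bag, and each bit occurs in consecutive bags. Concatenating the sequences for $q=2$ and $q=3$ gives a path decomposition whose bags have size at most $4(3w+5)+1\leq k$.
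$\blacksquare$

\begin{thebibliography}{99}
\bibitem{ABRW} M. Alekhnovich, E. Ben-Sasson, A. Razborov and A. Wigderson. Space complexity in propositional calculus. \emph{SIAM J. Comput.} 31(4), 2002.
\bibitem{AR} M. Alekhnovich and A. Razborov. Satisfiability, branch-width and Tseitin tautologies. \emph{Computational Complexity} 20(4), 2011.
\bibitem{BBI} P. Beame, C. Beck and R. Impagliazzo. Time-space tradeoffs in resolution: superpolynomial lower bounds for superlinear space. In \emph{STOC}, 2012.
\bibitem{BNT} C. Beck, J. Nordstr\"om and B. Tang. Some trade-off results for polynomial calculus. In \emph{STOC}, 2013.
\bibitem{Ben} E. Ben-Sasson. Size-space tradeoffs for resolution. \emph{SIAM J. Comput.} 38(6), 2009.
\bibitem{BIW} E. Ben-Sasson, R. Impagliazzo and A. Wigderson. Near optimal separation of tree-like and general resolution. \emph{Combinatorica} 24(4), 2004.
\bibitem{BN} E. Ben-Sasson and J. Nordstr\"om. Understanding space in proof complexity: separations and trade-offs via substitutions. In \emph{ICS}, 2011.
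\bibitem{BGIP} S. Buss, D. Grigoriev, R. Impagliazzo and T. Pitassi. Linear gaps between degrees for the polynomial calculus modulo distinct primes. \emph{J. Comput. Syst. Sci.} 62(2), 2001.
\bibitem{CEI} M. Clegg, J. Edmonds and R. Impagliazzo. Using the Groebner basis algorithm to find proofs of unsatisfiability. In \emph{STOC}, 1996.
\bibitem{RFJNP} S. F. de Rezende, N. Fleming, D. A. Janett, J. Nordstr\"om and S. Pang. Truly supercritical trade-offs for resolution, cutting planes, monotone circuits, and Weisfeiler--Leman. arXiv:2411.14267, 2024.
\bibitem{GMRS} M. G\"o\"os, G. Maystre, K. Risse and D. Sokolov. Supercritical tradeoffs for monotone circuits. arXiv:2411.14268, 2024.
\bibitem{Gri} D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theor. Comput. Sci.} 259, 2001.
\bibitem{Has} J. H{\aa}stad. On the correlation of parity and small-depth circuits. \emph{SIAM J. Comput.} 43(5), 2014.
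\bibitem{HN} T. Huynh and J. Nordstr\"om. On the virtue of succinct proofs: amplifying communication complexity hardness to time-space trade-offs in proof complexity. In \emph{STOC}, 2012.
\bibitem{ISW} Y. Ishai, A. Sahai and D. Wagner. Private circuits: securing hardware against probing attacks. In \emph{CRYPTO}, 2003.
\bibitem{Nor} J. Nordstr\"om. Pebble games, proof complexity, and time-space trade-offs. \emph{Logical Methods in Computer Science} 9(3), 2013.
\bibitem{PTC} W. Paul, R. Tarjan and J. Celoni. Space bounds for a game on graphs. \emph{Math. Systems Theory} 10, 1977.
\bibitem{RM} R. Raz and P. McKenzie. Separation of the monotone NC hierarchy. \emph{Combinatorica} 19(3), 1999.
\bibitem{Razgon} I. Razgon. Partial matching width and its application to lower bounds for branching programs. arXiv:1709.08890, 2017.
\end{thebibliography}

\appendix
\section{Proof of Theorem \ref{upper}}\label{app:upper}
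We construct refutations in resolution with weakening. PCR simulates an inference on clauses of width at most $t$ in $O(t)$ steps, using $O(1)$ additional monomials in memory \cite{ABRW}. It is enough to refute $\Phi_2(F,w)$ and $\Phi_3(F,w)$ separately, since this yields derivations of $s$ and $\neg s$ from $\Phi(F,w)$. Throughout, a variable $v$ of $F$ is read as true exactly when $X_v\neq0$.

{\bf Proof of (i).}
We represent any condition on elements of $Y$ by the CNF with one clause for each violating assignment to their bits. Suppose that at most two conditions imply another, and that together they involve $O(w)$ bits. Then the CNF of the conclusion can be derived in $2^{O(w)}$ steps: obtain each of its clauses by branching on all the other bits.

Let $C$ be a clause of $F$, and list the vertices of $H_C$ column by column. For each initial segment of the list, consider the sum of the constraints of its vertices. This equation involves at most $3w$ shares and at most $w+1$ edge variables. It follows from the equation of the previous segment and one constraint. By \eqref{total}, the last equation implies that $C$ is true. So this condition can be derived in $w^32^{O(w)}=2^{O(w)}$ steps.

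Now follow the given refutation of $F$, deriving for each of its clauses the condition that the clause is true. An inference involves at most six variables of $F$, hence $O(w)$ bits. The total number of steps is $L\cdot2^{O(w)}$.
$\blacksquare$

{\bf Proof of (ii).}
We give a decision tree of depth $O(d)$ for $\Phi_q(F,w)$. First simulate an optimal tree for $F$, answering a query to $v$ by reading all bits of its shares. After $O(wD(F))$ queries we reach a falsified clause $C$. All charges of $H_C$ are then known, and their sum is nonzero.

We now maintain a set $W$ of vertices of $H_C$ such that all edge variables between $W$ and its complement are known, and the sum of the constraints of $W$ is violated. Initially $W=V(H_C)$. If we split $W$ into two parts and read the edge variables between them, one of the parts has the same property. Halving the range of columns $O(\log w)$ times, with $O(w)$ queries each time, leaves a single column. Reading its $w-1$ edge variables exposes a violated constraint, and hence a falsified clause.

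A decision tree of depth $O(d)$ is a tree-like resolution refutation of length $2^{O(d)}$. Traversing it depth first keeps $O(d)$ clauses in memory.
$\blacksquare$

\section{Proof of Proposition \ref{peb}}\label{app:peb}
In the pebble game on a directed acyclic graph, a pebble may be placed on a vertex when all its predecessors carry pebbles, and may be removed at any time. Paul, Tarjan and Celoni \cite{PTC} proved that for every sufficiently large $n$ there is such a graph with $n$ vertices, in-degree at most $2$, and a vertex $v^*$ that cannot be pebbled without having $\Omega(n/\log n)$ pebbles on the graph simultaneously.

The variables of $P_n$ are the vertices of this graph. For each vertex $v$, there is a clause consisting of $v$ and the negations of its predecessors. The remaining clause is $\neg v^*$. Deriving the unit clauses $v$ in topological order gives the required refutation.

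Consider a node of a decision tree for $P_n$. Let $W_1$ be the set of vertices answered true on the way to this node, and let $W_0$ consist of $v^*$ and the vertices answered false. Suppose that the subtree at the node has depth at most $d$. We show by induction that, starting with pebbles on $W_1$, some vertex of $W_0$ can be pebbled using at most $d+1$ additional pebbles.

At a leaf, either $v^*\in W_1$ or some vertex of $W_0$ has all its predecessors in $W_1$, so one pebble suffices. Suppose that the node queries $v$. The subtree for the answer false lets us pebble a vertex of $W_0\cup\{v\}$ with $d$ additional pebbles. If this vertex is in $W_0$, we are done. Otherwise we keep the pebble on $v$, remove the other additional pebbles, and use the subtree for the answer true, which needs at most $d$ more.

At the root, this shows that $D(P_n)+1$ pebbles suffice for $v^*$. Hence $D(P_n)=\Omega(n/\log n)$.
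$\blacksquare$

\end{document}
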